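\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Circle Symmetry and Positive Ricci Curvature]{Four-Manifolds with Circle Symmetry and Positive Ricci Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Sha and Yang determined, up to homeomorphism, which simply connected closed four-manifolds carry positive Ricci curvature. For nontrivial fundamental groups the corresponding problem is open.

We solve it for two classes. A closed orientable four-manifold with a nontrivial circle action admits $\Ric>0$ if and only if its fundamental group is finite. A closed orientable four-manifold with finite cyclic fundamental group is homeomorphic to one with $\Ric>0$ if and only if it is homeomorphic to one with positive scalar curvature. Both results come from a construction, valid in every dimension, which lets a circle bundle over a Ricci-positive base degenerate along an arbitrary submanifold of codimension three.
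\end{abstract}

\section{Introduction}

A closed manifold with $\Ric>0$ has finite fundamental group by Myers' theorem, and a closed spin four-manifold with positive scalar curvature has zero signature by Lichnerowicz' theorem. Sha and Yang \cite{SY1,SY2} showed that for simply connected smooth four-manifolds, up to homeomorphism, nothing else obstructs positive Ricci curvature. It is an open problem to decide which four-manifolds with nontrivial fundamental group carry such a metric. The surgeries that produce positive scalar curvature are not available here, and even the effect of a connected sum with $\CP$ is not understood in general.

Our first result settles the problem, up to diffeomorphism, for orientable manifolds with continuous symmetry. All manifolds and actions are smooth, and closed manifolds are connected unless they arise as submanifolds.

\begin{theorem}\label{thm:circle}
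Let $M^4$ be a closed orientable four-manifold with a nontrivial circle action. Then $M$ admits a metric with $\Ric>0$ if and only if $\pi_1(M)$ is finite.
\end{theorem}

The second result assumes no symmetry. It extends the theorem of Sha and Yang to all finite cyclic groups.

\begin{theorem}\label{thm:cyclic}
Let $X^4$ be a closed oriented four-manifold with finite cyclic fundamental group. The following are equivalent:
\begin{enumerate}
\item $X$ is homeomorphic to a manifold with positive Ricci curvature;
\item $X$ is homeomorphic to a manifold with positive scalar curvature;
\item the universal cover of $X$ is not spin, or the signature of $X$ is zero.
\end{enumerate}
\end{theorem}

Both theorems are deduced from a statement about invariant metrics. An effective circle action is \emph{semifree} if it is free away from its fixed set. It is \emph{semifree near its fixed set} if this holds on a neighborhood of the fixed set; finite isotropy groups are then allowed elsewhere.

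\begin{theorem}\label{thm:invariant}
Let the circle act effectively on a closed four-manifold $M$, orientable or not, and semifreely near its fixed set. Then $M$ admits an invariant metric with $\Ric>0$ if and only if $\pi_1(M)$ is finite.
\end{theorem}

The geometric input is not special to dimension four. Start with a closed manifold $B$, a submanifold $Z\subset B$ of codimension three, and a circle bundle over the complement of a tube around $Z$. Close up each boundary component, either by coning off Hopf fibrations (a \emph{nut}) or by filling in the circles with discs (a \emph{bolt}). We call the result a \emph{circle manifold over $(B,Z)$}; the precise definition is in Section \ref{sec:def}. For instance, a closed manifold with a semifree circle action whose fixed set has codimension four is a circle manifold over its orbit space.

\begin{theorem}\label{thm:construction}
Let $M^n$, $n\ge4$, be a circle manifold over $(B,Z)$ with $Z\neq\emptyset$. If $B$ admits a metric with $\Ric>0$, then $M$ admits an $S^1$-invariant metric with $\Ric>0$.

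If a finite group $\Gamma$ acts compatibly and preserves the metric on $B$, then the metric on $M$ can be chosen $\Gamma$-invariant as well.
\end{theorem}

There is no assumption on the topology of $Z$, on its number of components, on the way it is embedded, or on the Euler class of the bundle.

\begin{remark}\rm
We comment on the hypotheses.
\begin{itemize}
\item[i)] In Theorem \ref{thm:cyclic} one cannot replace ``homeomorphic'' by ``diffeomorphic''. By \cite{HKW}, for every nontrivial finite cyclic group there are four-manifolds with that fundamental group and no metric of positive scalar curvature, whose universal covers have such a metric. These satisfy (3).
\item[ii)] Theorem \ref{thm:cyclic} does not extend to all finite groups. Every finite group is the fundamental group of a four-manifold with positive scalar curvature, whereas $\Ric\geq0$ bounds the number of generators \cite{KW}.
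\item[iii)] The metric in Theorem \ref{thm:circle} is invariant under some circle action, but not necessarily under the given one. Changing the action is the only step that uses orientability. We do not treat nonorientable manifolds whose action fails to be semifree near the fixed set.
\end{itemize}
\end{remark}

\subsection*{Broader Mathematical Context}

Grove and Ziller \cite{GZ} proved that a closed manifold of cohomogeneity one has an invariant metric with $\Ric>0$ exactly when its fundamental group is finite. Theorem \ref{thm:invariant} is a statement of the same kind in cohomogeneity three. For actions of $T^2$ on simply connected four-manifolds see \cite{BM} and the recent preprint \cite{T2}. The simply connected case of Theorem \ref{thm:circle} follows from Fintushel's classification \cite{Fi}, the Poincar\'e conjecture and \cite{SY1,SY2}. Some of these simply connected manifolds are now known to be Einstein \cite{Oz}. For invariant metrics of positive scalar curvature see \cite{Wi}.

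For free actions, Gilkey, Park and Tuschmann \cite{GPT} lift positive Ricci curvature from the base to any principal bundle with finite fundamental group. Theorem \ref{thm:construction} is a counterpart for circle actions with fixed points. Its hypothesis differs from that of Searle and Wilhelm \cite{SW}, who assume that the singular quotient metric of an invariant metric has positive Ricci curvature, and that the principal orbits have finite fundamental group. Our metric on $B$ is an arbitrary smooth one, and it is not a quotient metric of $M$.

The closest earlier constructions concern the case where $Z$ is finite. Bolts at points go back to Sha and Yang \cite{SY1} and to Anderson \cite{An}, who used the Riemannian Schwarzschild metric. Reiser \cite{Re} used bolts at points to prove that twisted suspensions of Ricci-positive manifolds are Ricci-positive. Bru\`e, Naber and Semola \cite{BNS} placed Taub--NUT type caps at $2k$ points on two Hopf fibers of $S^3$, keeping a finite symmetry group, and we use these caps in the same role. Connected sums with projective spaces have also been studied, by other methods, in \cite{Pe,Bu}.

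\section{Preliminaries}

\subsection{Curvature Formulas}

Let $\theta$ be a connection form on a principal circle bundle over $(W,h)$, with period $2\pi$ and curvature $F=d\theta$, and let $f>0$ be a function on $W$. For the metric $h+f^2\theta^2$, a unit vertical vector $U$ and a horizontal vector $V$, one has (see \cite[Chapter 9]{Besse}, \cite{GPT})
\begin{equation}\label{eq:Ric}
\begin{split}
\Ric(U,U)&=-\frac{\Delta f}{f}+\frac{f^2}{2}|F|^2\,,\\
\Ric(U,V)&=\frac12\big(f\,d^*F(V)-3F(\nabla f,V)\big)\,,\\
\Ric(V,V)&=\Ric_h(V,V)-\frac{\nabla^2f(V,V)}{f}-\frac{f^2}{2}|\iota_VF|^2\,.
\end{split}
\end{equation}
All operators on the right are those of $h$. Given $h$, we compare Ricci tensors for different $f$ and $\theta$ by regarding \eqref{eq:Ric} as a quadratic form on $\R\oplus TW$.

On a manifold of dimension $m$ we also have
\begin{equation}\label{eq:conf}
\Ric_{e^{-2\varphi}g}=\Ric_g+(m-2)\big(\nabla^2\varphi+d\varphi^2\big)+\big(\Delta\varphi-(m-2)|d\varphi|^2\big)g\,.
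\end{equation}

\subsection{Two Ricci-Flat Models}\label{sec:models}

Each model is a four-manifold $Y$ with an action of a compact group $G$, a commuting circle action, and a smooth map $\pi_\eps:Y\to\R^3$ which is $G$-equivariant and circle-invariant. Here $\eps>0$ is a scale. We write $y=\pi_\eps$, $r=|y|$ and $\rho=r+\eps$.

\smallskip
\emph{The nut.} Take $Y=\C^2$ and $G=\mathrm U(2)$, with the circle acting by scalars. Let $\pi_\eps$ be the quadratic Hopf map normalized by $r=\eps|w|^2/2$, and let $\vartheta$ be the Hopf connection form, pulled back radially to $\C^2\setminus\{0\}$. Put
\[
\sigma_\eps=\frac{\eps}{2r}\,|dy|^2\,,\qquad b_\eps^2=\Big(1+\frac{\eps}{2r}\Big)^{-1}.
\]

\emph{The bolt.} Take $Y=S^2\times\R^2$ and $G=\mathrm O(3)$, with the circle rotating $\R^2$. Let $\pi_\eps(\xi,u)=\eps(\frac12+|u|^2)\xi$, and let $\vartheta=d\tau$ be the angle form of $\R^2$. Put
\[
\sigma_\eps=\frac{\eps}{2r-\eps}\,dr^2\,,\qquad b_\eps^2=1-\frac{\eps}{2r}\,.
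\]

In both cases
\begin{equation}\label{eq:model}
g_\eps=|dy|^2+\sigma_\eps+\eps^2b_\eps(r)^2\,\vartheta^2
\end{equation}
extends to a smooth, invariant, Ricci-flat metric on $Y$, and $g_\eps=\eps^2g_1$. These are the Taub--NUT and the Riemannian Schwarzschild metrics \cite{Haw}. We will use three elementary properties.

First, $r$ is a smooth function on $Y$, and
\begin{equation}\label{eq:convex}
\nabla^2r\ge0\,,\qquad \Delta r\ge\frac1\rho\,,\qquad |dr|\le1\,.
\end{equation}
Indeed, write $g_\eps=dt^2+a^2g_{S^2}+\eps^2b_\eps^2\vartheta^2$. The functions $dr/dt=b_\eps$ and $a$ are increasing, so the Hessian of $r$ is nonnegative. Its trace is $2/(r+\eps/2)$ for the nut, and $(2r-\eps/2)/r^2$ with $r\geq\eps/2$ for the bolt.

Second, the circle grows at a definite rate:
\begin{equation}\label{eq:mass}
\partial_r\log b_\eps=\frac{\eps}{4r^2\pm2\eps r}\,,
\end{equation}
with the sign $+$ for the nut and $-$ for the bolt.

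Third, $\pi_\eps$ is $1$-Lipschitz. If $K$ is the Killing field of a unit element of the Lie algebra of $G$, then for $0\le j\le3$
\begin{equation}\label{eq:symbol}
|\nabla^j\pi_\eps|+|\nabla^jr|+|\nabla^jK|\le C\rho^{1-j}\,,\qquad |\mathrm{Rm}|\le C\rho^{-2}\,.
\end{equation}
These bounds are scale invariant, and for $\eps=1$ they can be read off from \eqref{eq:model}.

\subsection{Circle Manifolds over a Pair}\label{sec:def}

Let $B^{n-1}$ be a closed manifold and $Z=\bigsqcup Z_i$ a closed submanifold of codimension three. Let $N\to Z$ be a Euclidean vector bundle whose unit disc bundle $D(N)$ is embedded as a tubular neighborhood of $Z$. Let $P$ be a principal circle bundle over $B\setminus\operatorname{int}D(N)$. We close up the part of $\partial P$ that lies over the sphere bundle $S(N_i)$ in one of two ways.
\begin{enumerate}
\item \textit{Nut.} We are given a Hermitian bundle $E_i\to Z_i$ of rank two. The bundle $N_i$ is associated with it through $\mathrm U(2)\to\mathrm{SO}(3)$, and $P|_{S(N_i)}$ is the fiberwise Hopf fibration $S(E_i)\to S(N_i)$. We attach $D(E_i)$.
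\item \textit{Bolt.} The bundle $P|_{S(N_i)}$ is arbitrary. We attach the associated disc bundle over $S(N_i)$.
\end{enumerate}
The resulting closed $n$-manifold $M$ is a \emph{circle manifold over $(B,Z)$}. It has a semifree circle action. A nut contributes the fixed component $Z_i$, of codimension four, and a bolt contributes the fixed component $S(N_i)$, of codimension two.

A finite group acts \emph{compatibly} if it acts by automorphisms on $B$, $N$, $P$ and $\bigsqcup E_i$, respecting all of these identifications. It then acts on $M$ and commutes with the circle.

We extend $P$ radially to $B\setminus Z$. Replacing $D(N)$ by a thinner tube does not change $M$ up to equivariant diffeomorphism.

\section{Structure of the Metrics}

\subsection{Sketch of the Construction}

Away from $Z$ the metric on $M$ is close to the metric of $B$ with circle fibers of length about $2\pi\ell$, where $\ell\ll1$. The horizontal Ricci curvature is then positive. By \eqref{eq:Ric} the vertical Ricci curvature is positive if the fiber length is strictly superharmonic. No such function exists on a closed base, but there is one on the complement of a tube around $Z$, provided it may increase as we leave the tube. By \eqref{eq:mass} both models allow this, with logarithmic derivative of order at least $\ell$. The mixed Ricci terms are also of order $\ell$, so a vertical term of order $\ell^{3/2}$ is enough to absorb them.

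Inside the tube we replace each normal disc of $Z$ by a piece of a model. The second fundamental form of $Z$ would create an error of order $\eps/\rho^2$ in the Ricci tensor, which is too large. We therefore first change the metric of $B$ so that $Z$ is totally geodesic. This is always possible in codimension at least two. The remaining error is of order $\eps/\rho$, and by \eqref{eq:convex} it is absorbed by the conformal factor $e^{-2\Lambda\eps r}$ for a fixed large $\Lambda$.

\subsection{Some Examples}

When $B=S^3$ and $Z$ is finite, we obtain every semifree circle action on a simply connected closed four-manifold; see Section \ref{sec:inv}.

Fundamental groups other than three-manifold groups also occur. Let $\omega=e^{2\pi i/p}$, and let $(\Z/p)^2$ act on $S^3\times S^1\subset\C^3$ by
\[
(a,b)\cdot(z_1,z_2,u)=(\omega^az_1,\omega^bz_2,\omega^{a+b}u)\,.
\]
Place bolts along a free orbit in $S^3$. The action on the resulting simply connected manifold is free, so the quotient has $\Ric>0$ and fundamental group $(\Z/p)^2$.

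In higher dimensions, Levine \cite{Le} associates with each knotted sphere of codimension three in $S^{n-1}$ a semifree circle action on a homotopy $n$-sphere, with the given knot as the image of the fixed set in the orbit space. By Theorem \ref{thm:construction}, all of these actions preserve metrics with $\Ric>0$.

\section{Proof of Theorem \ref{thm:construction}}

Every choice below is either canonical or can be made $\Gamma$-invariantly, and we use the same parameters on components of $Z$ that lie in the same $\Gamma$-orbit. We will not mention $\Gamma$ again in this section.

The first step takes place on the base.

\begin{lemma}\label{lem:geodesic}
Let $B$ be a closed manifold with $\Ric>0$, and let $Z\subset B$ be a closed submanifold of codimension at least two. Then $B$ has a metric with $\Ric>0$ for which $Z$ is totally geodesic.
\end{lemma}

Fix such a metric $g_B$. By the uniqueness of tubular neighborhoods, after pulling $g_B$ back by a diffeomorphism we may assume that, near $Z$, the embedding $D(N)\subset B$ is the normal exponential map and the Euclidean structure of $N$ is the induced one. Thus the norm $r$ on $N$ is the distance from $Z$.

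For each component of $Z$ let $(Y,G)$ be the corresponding model. Let $Q\to Z_i$ be the bundle of unitary frames of $E_i$ for a nut, and the bundle of orthonormal frames of $N_i$ for a bolt. Then $N_i=Q\times_G\R^3$. Choose a connection on $Q$ that induces the normal connection of $Z_i$. For a nut this amounts to choosing a unitary connection on $\det E_i$. Put
\[
X=Q\times_GY\,,\qquad \Pi:X\to N_i\ \text{ the map induced by }\pi_\eps\,.
\]
Away from the fixed set of the circle, $X$ is a circle bundle over an open subset of $N_i$. It has a connection form $\theta_X$ which equals $\vartheta$ on the fibers $Y$ and vanishes on horizontal vectors. This form is pulled back radially from $S(N_i)$, so it does not depend on $\eps$.

For a nut, $X=E_i$ and this circle bundle is $P$. For a bolt, $X=S(N_i)\times\R^2$, the circle bundle is trivial and $\theta_X=d\tau$.

Fix a connection $\theta$ on $P$ which is pulled back radially near $Z$ and equals $\theta_X$ near each nut.

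\begin{lemma}\label{lem:model}
There is $r_0>0$, which may be taken arbitrarily small, with the following property. For every component of $Z$ and all small $\eps$, the set $\{r\le2r_0\}\subset X$ carries an invariant metric with $\Ric>0$. Away from the fixed set it has the form $h_\eps+f_\eps(r)^2\theta_X^2$, where:
\begin{enumerate}
\item $h_\eps\to g_B$ smoothly on $\{r_0/2\le r\le2r_0\}$ as $\eps\to0$, and the $h_\eps$-gradient of $r$ is parallel to $\partial_r$;
\item $f_\eps(r_0)\le\eps$, it depends continuously on $\eps$, and $f_\eps(r_0)/\eps\to1$;
\item $f_\eps'(r_0)\ge\eps f_\eps(r_0)$.
\end{enumerate}
\end{lemma}

Fix such an $r_0$, so small that $\theta$ has the form above on $\{r\le 2r_0\}$. By a \emph{cap} we mean a component of the part of $M$ that lies over $\{r\le2r_0\}$, including its fixed set. The next lemma twists the bolts by $P$ and gives all caps the same fiber length.

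\begin{lemma}\label{lem:cap}
Let $\delta>0$. For all small $\ell>0$, each cap carries an invariant metric with $\Ric>0$ which over $\{r_0/2\le r\le2r_0\}$ has the form $h+f_{\rm in}(r)^2\theta^2$, with
\[
\|h-g_B\|_{C^2}\le\delta\,,\qquad f_{\rm in}(r_0)=\ell\,,\qquad f_{\rm in}'(r_0)\ge\ell^2\,.
\]
\end{lemma}

Let $B_0\subset B$ be the complement of $\{r<r_0\}$. It is connected and has nonempty boundary. Let $v$ solve
\[
\Delta_{g_B}v=-1\ \text{ in }B_0\,,\qquad v=0\ \text{ on }\partial B_0\,,
\]
and extend $v$ smoothly across $\partial B_0$. Put $f_{\rm out}=\ell(1+\ell^{3/2}v)$.

\begin{lemma}\label{lem:bulk}
There is $\delta_0>0$ such that the following holds for all small $\ell$. If $\|h-g_B\|_{C^2(B_0)}\le\delta_0$, then $h+f_{\rm out}^2\theta^2$ has $\Ric>0$ over $B_0$. Moreover $f_{\rm out}=\ell$ and $\partial_rf_{\rm out}<\ell^2$ on $\partial B_0$.
\end{lemma}

We prove the four lemmas in turn, and then glue the pieces in Section \ref{sec:glue}.

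\subsection{Proof of Lemma \ref{lem:geodesic}}

We combine a logarithmic cutoff with a conformal correction. Cutoffs of this kind are standard when the $1$-jet of the metric along $Z$ is kept fixed; see \cite{BH}. Here the $1$-jet changes, and the conformal factor pays for this. Conformal corrections of Ricci curvature go back to \cite{Au,Eh}.

Let $g$ be the given metric, and let $r$ be the distance from $Z$. Identify a tube around $Z$ with a disc bundle in the normal bundle by the exponential map. Let $g_0$ be the \emph{connection metric} on the normal bundle. It is $g|_Z$ on the horizontal spaces of the normal connection and Euclidean on the fibers, and these are orthogonal. The zero section is totally geodesic for $g_0$, being the fixed set of the isometry $-1$. The smooth tensor $k=g_0-g$ vanishes along $Z$, so
\[
|k|\le Cr\,,\qquad |\nabla k|+|\nabla^2k|\le C\,.
\]

Given small $r_1,\delta>0$, choose $a\in(0,r_1)$ and a function $\chi(r)\in[0,1]$ with
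\[
\chi=1\ \text{ on }[0,a]\,,\qquad \chi=0\ \text{ on }[r_1,\infty)\,,\qquad |r\chi'|+|r^2\chi''|\le\delta\,.
\]
A slowly varying function of $\log r$ will do. Set $g_1=g+\chi k$ and $\varrho=\sqrt{r^2+a^2}$. Below, $C$ is independent of $r_1$, $\delta$ and $a$.

Since $|\nabla^2r|\le C/r$, and since $\chi'$ is supported where $\varrho\le\sqrt2\,r$, we have
\[
|\chi k|\le Cr\,,\qquad |\nabla(\chi k)|\le C\,,\qquad |\nabla^2(\chi k)|\le C(1+\delta/\varrho)\,.
\]
Hence
\begin{equation}\label{eq:loss}
\Ric_{g_1}\ge-C(1+\delta/\varrho)\,g_1\qquad\text{on }\{r\le r_1\}\,.
\end{equation}

In Fermi coordinates $(z,y)$ we have $r=|y|$, and the Christoffel symbols of $g_1$ are bounded. Therefore
\[
\nabla^2_{g_1}\varrho=\varrho^{-1}\big(|dy|^2-d\varrho^2\big)+O(1)\,.
\]
The form $|dy|^2-d\varrho^2\ge|dy|^2-dr^2$ is nonnegative. Its $g_1$-trace is at least $1-Cr$, because the codimension is at least two. Thus
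\begin{equation}\label{eq:gain}
\nabla^2_{g_1}\varrho\ge-Cg_1\,,\qquad \Delta_{g_1}\varrho\ge\frac1\varrho-C\,.
\end{equation}

Let $\zeta(r)$ be a cutoff which is $1$ on $[0,r_2]$ and $0$ on $[2r_2,\infty)$, where $r_1\le r_2$. For $0<t\le1$ put
\[
g'=e^{-2t\zeta\varrho}g_1\,.
\]
We choose the parameters in the following order.

First fix $r_2$ so small that \eqref{eq:conf} and \eqref{eq:gain} give
\[
\Ric_{g'}\ge\Ric_{g_1}+\frac{t}{2\varrho}\,g_1\qquad\text{on }\{r\le r_2\}\,.
\]
Next, on $\{r\ge r_2\}$ we have $g_1=g$, and the $C^2$ norm of $\zeta\varrho$ is bounded independently of $a$. So we can fix $t$ such that $\Ric_{g'}>0$ there. Finally, take $r_1$ and $\delta$ with $C(2r_1+\delta)<t/2$. Then \eqref{eq:loss} gives $\Ric_{g'}>0$ on $\{r\le r_1\}$. On $\{r_1\le r\le r_2\}$ this holds because $g_1=g$.

Near $Z$ we have $g_1=g_0$, and $d\varrho=0$ along $Z$. Hence $Z$ is totally geodesic for $g'$. \qed

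\subsection{Proof of Lemma \ref{lem:model}}

Let $g_0$ be the connection metric of $N_i$, and put $e=g_B-g_0$ on a small tube $\{r\le r_1\}$. The first order terms of $g_B$ in Fermi coordinates are given by the normal connection and the second fundamental form. Since $Z$ is totally geodesic, it follows that
\begin{equation}\label{eq:e}
|\partial^je|\le Cr^{2-j}\qquad(j=0,1,2)\,.
\end{equation}
By the Gauss lemma we also have $e(\partial_r,\cdot)=0$.

Let $g_X$ be the connection metric on $X\to Z_i$ with fiber $(Y,g_\eps)$, and define
\[
\hat g=g_X+\Pi^*e\qquad\text{on }\{r\le r_1\}\subset X\,.
\]
This is a smooth invariant tensor. It is positive definite for small $r_1$, because $\Pi$ is $1$-Lipschitz from $g_X$ to $g_0$. Away from the fixed set, \eqref{eq:model} gives
\begin{equation}\label{eq:ghat}
\hat g=g_B+\sigma_\eps+\eps^2b_\eps^2\,\theta_X^2\,,
\end{equation}
where $\sigma_\eps$ is extended to $N_i$ so as to vanish on horizontal vectors.

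\medskip
\noindent\textbf{Claim:} If $r_1$ is small, there is $C$, independent of $\eps\le r_1$, such that on $\{r\le r_1\}$
\begin{gather}
\nabla_{\hat g}^2r\ge-C\rho\,\hat g\,,\qquad \Delta_{\hat g}r\ge\frac1\rho-C\rho\,,\qquad |dr|_{\hat g}\le C\,,\label{eq:claim1}\\
\Ric_{\hat g}\ge\Pi^*\Ric_{g_B}-C\,\frac\eps\rho\,\hat g\,.\label{eq:claim2}
\end{gather}

Fix $x\in X$ over $z_0\in Z_i$, and let $\rho=\rho(x)$. Take normal coordinates $z$ on $Z_i$ centered at $z_0$, and trivialize $Q$ by radial parallel transport. Then $g_Z=|dz|^2+O(|z|^2)$, and the connection form $A=(A^a)$ vanishes at $z=0$. The derivatives of $g_Z$ and $A$ are bounded uniformly in $z_0$.

Let $g_\times=|dz|^2+g_\eps$ be the Ricci-flat product metric on $\R^{n-4}\times Y$, and let $K_a$ be the Killing fields of $G$. Then
\[
\hat g-g_\times=\big(g_Z-|dz|^2\big)+2A^a\odot K_a^\flat+\langle K_a,K_b\rangle A^aA^b+\Pi^*e\,.
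\]
By \eqref{eq:symbol} and \eqref{eq:e}, at the point $x$ we have
\[
|\nabla^j(\hat g-g_\times)|_{g_\times}\le C\rho^{2-j}\qquad(j=0,1,2)\,.
\]
Together with \eqref{eq:convex} and \eqref{eq:symbol} this gives \eqref{eq:claim1}. It also gives $|\Ric_{\hat g}|\le C$. The latter proves \eqref{eq:claim2} on $\{r\le R\eps\}$ for any fixed $R$, since $\eps/\rho\geq1/(R+1)$ there.

Now suppose that $r(x)\ge R\eps$, with $R$ large. Near $x$ write $\vartheta=d\tau+\vartheta_0$, where $\tau$ is a local fiber coordinate and $\vartheta_0$ is pulled back from a small disc in $S^2$. Use the coordinates
\[
z/\rho\,,\qquad y/\rho\,,\qquad s=\eps\tau/\rho\,.
\]
Let $g_E$ be the Euclidean metric of these coordinates, and let $\|\cdot\|$ denote the norm of the $2$-jet at $x$. Define $\alpha,\beta,\gamma$ by
\[
\rho^{-2}g_\times=g_E+\alpha\,,\qquad \rho^{-2}g_B+ds^2=g_E+\beta\,,\qquad \rho^{-2}\hat g=g_E+\alpha+\beta+\gamma\,.
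\]
Formula \eqref{eq:model} gives $\|\alpha\|\le C\eps/\rho$. In the rescaled coordinates $\|A\|\le C\rho^2$, and together with \eqref{eq:e} this gives $\|\beta\|\le C\rho^2$.

By \eqref{eq:ghat}, the tensor $\gamma$ is the difference between $\rho^{-2}(\sigma_\eps+\eps^2b_\eps^2\theta_X^2)$ and the same expression with $A=0$. The coefficients of $\sigma_\eps$ are of order $\eps/\rho$, and
\[
\frac\eps\rho\,\theta_X=\frac\eps\rho\,\vartheta+\frac\eps\rho\,\vartheta(K_a)A^a\,.
\]
Hence $\|\gamma\|\le C(\eps/\rho)\rho^2=C\eps\rho$.

The Ricci tensor $\mathcal R(\eta)$ of $g_E+\eta$ at $x$ is a smooth function of the $2$-jet of $\eta$, and $\mathcal R(0)=0$. For $R$ large and $r_1$ small all of our jets are small. Taylor's theorem then gives
\[
\mathcal R(\alpha+\beta+\gamma)=\mathcal R(\alpha)+\mathcal R(\beta)+O\big(\|\alpha\|\|\beta\|+\|\gamma\|\big)\,.
\]
Here $\mathcal R(\alpha)=0$ and $\mathcal R(\beta)=\Pi^*\Ric_{g_B}$. The error is $O(\eps\rho)$ relative to $g_E$, that is, $O(\eps/\rho)$ relative to $\hat g$. This proves the claim.

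\medskip
The metric we want is $\check g=e^{-2\Lambda\eps r}\hat g$. By \eqref{eq:conf}, the claim, and $\Pi^*\Ric_{g_B}\ge0$, there is $C_0$, independent of $\Lambda$ and $\eps$, such that
\[
\Ric_{\check g}\ge\frac\eps\rho\Big(\Lambda-C_0-C_0\Lambda\rho^2-C_0\Lambda^2\eps\rho\Big)\hat g\,.
\]
We take one $C_0$ for all components of $Z$. Put $\Lambda=4C_0$, and choose $r_0\le r_1/2$ with
\[
9C_0r_0^2\le\frac14\,,\qquad \frac1{8r_0^2}\ge\Lambda+1\,.
\]
On $\{r\le2r_0\}$ we have $\rho\le3r_0$ for small $\eps$, so the bracket is at least $2C_0-3C_0\Lambda^2\eps r_0$. This is positive for small $\eps$.

By \eqref{eq:ghat}, the metric $\check g$ has the required form, with
\[
h_\eps=e^{-2\Lambda\eps r}(g_B+\sigma_\eps)\,,\qquad f_\eps=\eps\,b_\eps\,e^{-\Lambda\eps r}\,.
\]
Properties (1) and (2) follow from these formulas and the Gauss lemma. Property (3) follows from \eqref{eq:mass}, since
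\[
\partial_r\log f_\eps(r_0)\ge\frac{\eps}{8r_0^2}-\Lambda\eps\ge\eps\,. \tag*{\qed}
\]

\subsection{Proof of Lemma \ref{lem:cap}}

For a nut, choose $\eps$ with $f_\eps(r_0)=\ell$. This is possible by Lemma \ref{lem:model}(2), and we have $\ell\le\eps\le2\ell$. Parts (1) and (3) of that lemma give the conclusion for small $\ell$.

For a bolt, fix $\eps$ once and for all so that $\|h_\eps-g_B\|_{C^2}\le\delta$ on the collar. Write $h=h_\eps$ and $f_0=f_\eps$. Thus
\[
\check g=h+f_0^2\,d\tau^2
\]
is a smooth metric on $S(N_i)\times D^2$, and $\Ric_{\check g}\ge c\,\check g$ for some $c>0$. The orbit space $W$ is the product of $S(N_i)$ with a compact interval. The metric $h$ is smooth up to $\partial W$, since it is the restriction of $\check g$ to a slice $\{\tau=\mathrm{const}\}$. By \eqref{eq:Ric} the tensor $\nabla^2f_0/f_0$ is bounded.

For $0<\kappa\le\frac12$ and $\lambda>0$ put
\[
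\psi(s)=s\Big(1+\frac{s^2}{\lambda^2}\Big)^{-\kappa/2},\qquad f_{\rm in}=\psi(f_0)\,,\qquad g=h+f_{\rm in}^2\theta^2\,.
\]

\medskip
\noindent\textbf{Claim 1:} $g$ extends smoothly to the disc bundle associated with $P|_{S(N_i)}$.
\smallskip

Locally over $S(N_i)$ we have $\theta=d\tau+\alpha$, where $\alpha$ is a smooth form on $S(N_i)$. Both $f_0^2=\check g(\partial_\tau,\partial_\tau)$ and $\xi=f_0^2d\tau=\check g(\partial_\tau,\cdot)$ are smooth, and they vanish on the fixed set. The function $w(u)=\big((1+u/\lambda^2)^{-\kappa}-1\big)/u$ is smooth at $0$. The claim follows from the identity
\[
g=\check g+2\,\xi\odot\alpha+f_0^2\alpha^2+w(f_0^2)\,(\xi+f_0^2\alpha)^2\,.
\]

\noindent\textbf{Claim 2:} If $\kappa$ is small and $\lambda$ is small depending on $\kappa$, then $\Ric_g>0$.
\smallskip

Let $q=s\psi'/\psi=1-\kappa s^2/(\lambda^2+s^2)$. Then
\[
1-\kappa\le q\le1\,,\qquad \frac{s^2\psi''}{\psi}=sq'+q(q-1)\le0\,.
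\]
Consequently, with $C$ independent of $\kappa$ and $\lambda$,
\[
\frac{\nabla^2f_{\rm in}}{f_{\rm in}}=q\,\frac{\nabla^2f_0}{f_0}+\frac{\psi''}{\psi}\,df_0^2\le\frac{\nabla^2f_0}{f_0}+C\kappa\,h\,.
\]
The form $F=d\theta$ is pulled back from $S(N_i)$. Hence $F$ and $d^*F$ are bounded on $W$, and $F(\nabla f_{\rm in},\cdot)=0$ by Lemma \ref{lem:model}(1). Comparing \eqref{eq:Ric} for $g$ and for $\check g$, we obtain
\[
\Ric_g\ge\big(c-C\kappa-C\sup f_{\rm in}\big)\,g
\]
whenever $\sup f_{\rm in}\le1$. This holds away from the fixed set, and hence everywhere by continuity. Fix $\kappa$ with $C\kappa\le c/2$. Since $\psi\le\lambda^\kappa s^{1-\kappa}$, we have $\sup f_{\rm in}\to0$ as $\lambda\to0$, and the claim follows.

\medskip
As $\lambda\to0$, the number $f_{\rm in}(r_0)$ takes every small positive value $\ell$. For $\ell\le\eps/2$ we have
\[
f_{\rm in}'(r_0)=q\,\frac{f_0'(r_0)}{f_0(r_0)}\,\ell\ge\frac\eps2\,\ell\ge\ell^2\,. \tag*{\qed}
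\]

\subsection{Proof of Lemma \ref{lem:bulk}}

Choose $\delta_0,c>0$ such that every $h$ as in the statement satisfies $\Ric_h\ge2c\,h$ and $\Delta_hv\le-\frac12$ on $B_0$. The tensors $dv$, $\nabla^2v$, $F$ and $d^*F$ are bounded uniformly in $h$. For small $\ell$ and unit vectors $U$, $V$, formula \eqref{eq:Ric} gives
\[
\Ric(U,U)\ge\tfrac14\ell^{3/2}\,,\qquad |\Ric(U,V)|\le C\ell\,,\qquad \Ric(V,V)\ge c\,.
\]
Since $C^2\ell^2<\frac c4\ell^{3/2}$ for small $\ell$, the Ricci tensor is positive definite. On $\partial B_0$ we have $v=0$ and $\partial_rf_{\rm out}\le C\ell^{5/2}<\ell^2$. \qed

\subsection{Gluing}\label{sec:glue}

The last step is an elementary invariant case of Perelman's gluing principle \cite{Pe}.

Apply Lemma \ref{lem:cap} with $\delta$ much smaller than $\delta_0$, and fix $\ell$ small enough for Lemmas \ref{lem:cap} and \ref{lem:bulk}. Using a cutoff on $\{3r_0/2\le r\le2r_0\}$, interpolate between the base metrics of the caps and $g_B$. This gives a single base metric $h$ with $\|h-g_B\|_{C^2(B_0)}\le\delta_0$.

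On a thin collar around $\{r=r_0\}$, both $h+f_{\rm in}^2\theta^2$ and $h+f_{\rm out}^2\theta^2$ have positive Ricci curvature. Call their Ricci forms $\Ric_{\rm in}$ and $\Ric_{\rm out}$. The function $u=f_{\rm in}-f_{\rm out}$ vanishes on $\{r=r_0\}$ and satisfies $\partial_ru>0$ there. After shrinking the collar, $u$ has the sign of $r-r_0$.

Let $\chi_s$ be a smooth convex function with $\chi_s(t)=\max\{t,0\}$ for $|t|\ge s$. On the collar put
\[
f=f_{\rm in}-\chi_s(u)\,,\qquad \mu=\chi_s'(u)\in[0,1]\,.
\]
For small $s$, the function $f$ equals $f_{\rm in}$ near the inner boundary of the collar and $f_{\rm out}$ near the outer boundary. Where $|u|\le s$ it differs from each of them by $O(s)$, and
\begin{align*}
df&=(1-\mu)\,df_{\rm in}+\mu\,df_{\rm out}\,,\\
\nabla^2f&=(1-\mu)\nabla^2f_{\rm in}+\mu\nabla^2f_{\rm out}-\chi_s''(u)\,du^2\,.
\end{align*}
The last term enters only the first and third lines of \eqref{eq:Ric}, and its contribution to both is nonnegative. Therefore the Ricci form of $h+f^2\theta^2$ is at least
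\[
(1-\mu)\Ric_{\rm in}+\mu\Ric_{\rm out}-O(s)\,,
\]
which is positive for small $s$. We have obtained a smooth invariant metric with $\Ric>0$ on all of $M$. \qed

\section{Proof of Theorems \ref{thm:circle}, \ref{thm:cyclic} and \ref{thm:invariant}}

The ``only if'' parts of Theorems \ref{thm:circle} and \ref{thm:invariant} are Myers' theorem. If $\pi_1(M)$ is finite, then the universal cover $\widetilde M$ has Euler characteristic $2+b_2(\widetilde M)>0$. Hence $\chi(M)>0$, and every circle action on $M$ has a fixed point.

\subsection{Proof of Theorem \ref{thm:invariant}}\label{sec:inv}

Let $\Gamma=\pi_1(M)$ be finite. Since the action has a fixed point, it lifts to $\widetilde M$, where it commutes with $\Gamma$. The lifted action is again effective and semifree near its fixed set. We will exhibit $\widetilde M$ as a circle manifold over $S^3$.

Let $M^\circ$ be the complement of an open $(\Gamma\times S^1)$-invariant tubular neighborhood of the fixed set in $\widetilde M$, and put $W=M^\circ/S^1$. Since $\widetilde M$ is orientable, the slice representation of each finite isotropy group is a faithful representation of a cyclic group in $\mathrm{SO}(3)$. Thus $W$ is a compact orientable three-orbifold. Its singular set is a link in the interior, with orders $\alpha_1,\dots,\alpha_k\geq2$.

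The group $\pi_1^{\rm orb}(W)$ is the quotient of $\pi_1(M^\circ)$ by the class of a principal orbit. The trivial group $\pi_1(\widetilde M)$ is the quotient of $\pi_1(M^\circ)$ by the meridians of the fixed surfaces, and these are principal orbits. It follows that $\pi_1^{\rm orb}(W)$ is trivial.

In particular the underlying manifold of $W$ is simply connected, and its boundary consists of two-spheres. The first homology of the link complement is then free on the meridians, so
\[
0=H_1^{\rm orb}(W)=\Z/\alpha_1\oplus\dots\oplus\Z/\alpha_k\,.
\]
Hence $k=0$, and $M^\circ\to W$ is a principal bundle.

Each boundary sphere of $W$ is either the projectivized tangent space $\mathbb P(\C^2)$ at an isolated fixed point, or a copy of a fixed surface. The stabilizer in $\Gamma$ of an isolated fixed point is trivial. The stabilizer of a fixed sphere acts on it by a finite group of diffeomorphisms, and such an action is conjugate to an orthogonal one. We can therefore attach three-balls to $W$ equivariantly. This gives a closed simply connected three-manifold $B$ with a smooth $\Gamma$-action.

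Let $Z\subset B$ be the set of centers of the balls. Then $\widetilde M$ is a circle manifold over $(B,Z)$, with nuts at the isolated fixed points and bolts at the fixed spheres, and $\Gamma$ acts compatibly.

By Perelman's solution of the Poincar\'e conjecture \cite{MT}, the manifold $B$ is diffeomorphic to $S^3$. Every smooth action of a finite group on $S^3$ is smoothly conjugate to an orthogonal one \cite{DL}, so $B$ has a $\Gamma$-invariant round metric. Theorem \ref{thm:construction} gives a $(\Gamma\times S^1)$-invariant metric with $\Ric>0$ on $\widetilde M$, and this metric descends to $M$. \qed

\subsection{Proof of Theorem \ref{thm:circle}}

After dividing by its kernel we may assume that the action is effective. By Theorem \ref{thm:invariant} it suffices to prove the following lemma. It is a form of Pao's replacement trick \cite{Pao}; see also \cite{Fi,Ba}. We include a proof.

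\begin{lemma}
Let $M^4$ be closed and oriented, with an effective circle action that has a fixed point. Then $M$ has an effective circle action that has a fixed point and is semifree near its fixed set.
\end{lemma}

\begin{proof}
Call an action as in the conclusion \emph{good}.

\medskip
\noindent\textbf{Claim:} If $M'$ has a good action, then so do $M'\#\CP$ and $M'\#\CPb$.
\smallskip

At every fixed point there is an invariant complex structure on the tangent space for which the weights are $(1,0)$ or $(1,1)$. The complex blow-up at such a point has a good action. It is $M'\#\CPb$ or $M'\#\CP$, according to whether the complex orientation agrees with that of $M'$.

At a point of a fixed surface we can realize both orientations, by conjugating the trivial summand. If all fixed points are isolated, the localization formula for $\int_{M'}1=0$ shows that the two orientations occur at equally many of them. This proves the claim.

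\medskip
At an isolated fixed point the weights $(a,b)$ are nonzero coprime integers. We argue by induction on
\[
c=\sum\big(|a|+|b|-2\big)\,,
\]
where the sum runs over the isolated fixed points. If $c=0$ the action is good.

Otherwise let $\alpha\ge2$ be the largest absolute value of a weight. Let $S$ be the component of the fixed set of $\Z/\alpha$ through a point where this weight occurs. Then $S$ is a closed surface on which the circle acts nontrivially and with a fixed point, so it is $S^2$ or $\mathbb{RP}^2$.

If $S$ were $\mathbb{RP}^2$, it would contain an orbit with isotropy group $\Z/2\alpha$. A generator would act on the slice as a rotation of order $2\alpha\ge4$ with an eigenvalue $-1$, which is impossible. Hence $S$ is a sphere, rotated with weight $\alpha$.

The normal bundle of $S$ is an equivariant complex line bundle. It is determined by its weights $\beta_0,\beta_1$ at the two poles, and its degree is $\pm(\beta_0-\beta_1)/\alpha$. The $\beta_i$ are coprime to $\alpha$, so maximality gives $0<|\beta_i|<\alpha$. Therefore the degree is $0$ or $\pm1$.

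\smallskip
\emph{Degree $\pm1$.} A neighborhood of $S$ is equivariantly the blow-up of a ball with weights $(\beta_0,\beta_1)$. Blowing down, we write $M$ as $M'\#\CP$ or $M'\#\CPb$, where $M'$ has an effective action with a fixed point and with smaller $c$. We conclude by induction and the claim.

\smallskip
\emph{Degree $0$.} Now $\beta_0=\beta_1=\beta$, and a neighborhood of $S$ is $S^2\times D^2$ with the action
\[
\lambda\cdot(x,z)=\big(R(\lambda^\alpha)x,\lambda^\beta z\big)\,,
\]
where $R:S^1\to\mathrm{SO}(3)$ is the rotation about a fixed axis. Choose $j\in\Z$ such that $\alpha'=\alpha-2j\beta$ satisfies $|\alpha'|\le|\beta|<\alpha$.

The loop $z\mapsto R(z^{-2j})$ is contractible in $\mathrm{SO}(3)$. Hence there is a diffeomorphism $\Phi$ of $S^2\times D^2$ which near the boundary is given by
\[
\Phi(x,z)=\big(R((z/|z|)^{-2j})x,z\big)\,.
\]
Near the boundary, $\Phi$ conjugates our action to the one with $(\alpha,\beta)$ replaced by $(\alpha',\beta)$. Pull the latter action back by $\Phi$ on all of $S^2\times D^2$, and keep the old action outside. This gives a new smooth effective action on the same manifold $M$. It has fixed points and smaller $c$, so we conclude by induction.
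\end{proof}

\subsection{Proof of Theorem \ref{thm:cyclic}}

Clearly (1) implies (2). Suppose that (3) fails. Then the universal cover of any manifold homeomorphic to $X$ is spin and has nonzero signature, so (2) fails by Lichnerowicz' theorem. It remains to show that (3) implies (1).

We use the classification of Hambleton and Kreck \cite[Theorem C]{HK}. A closed oriented four-manifold with finite cyclic fundamental group is determined up to homeomorphism by that group, its intersection form on $H_2/\mathrm{Tors}$, its Kirby--Siebenmann invariant, and its $w_2$-type. The three types are:
\begin{itemize}
\item[(I)] the universal cover is not spin;
\item[(II)] the manifold is spin;
\item[(III)] the manifold is not spin, but its universal cover is.
\end{itemize}
The Kirby--Siebenmann invariant vanishes for smooth manifolds.

Let $\pi_1(X)=\Z/p$. Let $L^\circ$ be the lens space $L(p,1)$ with an open ball removed. For $e\in H^2(L^\circ;\Z)=\Z/p$, let $\Sigma_e$ be the boundary of the disc bundle over $L^\circ$ with Euler class $e$. This is the twisted suspension of the lens space considered in \cite{Re}. It has a semifree circle action whose fixed set is one two-sphere.

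By van Kampen's theorem the projection $\Sigma_e\to L^\circ$ is an isomorphism on $\pi_1$. Since $\chi(\Sigma_e)=2$, we have $b_2(\Sigma_e)=0$. As $L^\circ$ is parallelizable, $w_2(\Sigma_e)$ is the pullback of $e$ modulo $2$. The group $H^2(L^\circ;\Z/2)=H^2(\Z/p;\Z/2)$ injects into $H^2(\Sigma_e;\Z/2)$. Hence $\Sigma_0$ has type (II), and $\Sigma_1$ has type (III) when $p$ is even. Here $1$ denotes a generator of $\Z/p$.

The manifolds $\CP$, $\CPb$ and $S^2\times S^2$ have semifree circle actions with a fixed sphere. Taking equivariant connected sums at points of fixed spheres, we obtain semifree actions on
\begin{equation}\label{eq:list}
\Sigma_0\,\#\,a\,\CP\,\#\,b\,\CPb\,,\qquad \Sigma_e\,\#\,k\,(S^2\times S^2)
\end{equation}
for all $a,b,k\ge0$. By Theorem \ref{thm:invariant}, all of these manifolds have metrics with $\Ric>0$.

Suppose that $X$ has type (I). Then $w_2$ is nonzero on a spherical class, so the intersection form is odd. If it is indefinite, it is diagonal by the classification of unimodular forms. If it is definite, it is diagonal by Donaldson's theorem, which holds for any fundamental group \cite{Do}. Hence $X$ is homeomorphic to a manifold of the first kind in \eqref{eq:list}, with $a+b\ge1$.

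Suppose that $X$ has type (II) or (III). Then $w_2(X)$ is pulled back from $H^2(\Z/p;\Z/2)$; in particular type (III) forces $p$ to be even. Since $H_2(\Z/p;\Z)=0$, the class $w_2(X)$ vanishes on integral homology, and the intersection form is even. By (3) its signature is zero, so it is a sum of $k\geq0$ hyperbolic planes. Hence $X$ is homeomorphic to $\Sigma_0\#k(S^2\times S^2)$ in type (II), and to $\Sigma_1\#k(S^2\times S^2)$ in type (III). \qed

\end{document}
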